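\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\tH}{\tilde H}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sym}{Sym}
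\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}

\begin{document}

\title{On the Calegari--Emerton conjecture for split groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Calegari--Emerton conjecture, with $p$ inverted, for the split
group $G_2$ over $\Q$.
We also prove, again with $p$ inverted, the codimension bound which the
conjecture predicts in the lowest degree of completed Borel--Moore homology.
This is done for $\SL_n$ at every prime, and for every split simple group
when $p\ge 5$.
The bound is quadratic in the rank; for $\SL_n$ we obtain it from Mantel's
theorem on triangle-free graphs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

\subsection{Completed homology of arithmetic quotients}

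Let $\bG$ be a simply connected, almost simple Chevalley group over $\Z$,
of rank $r\ge 2$ and with root system $\Phi$.
Its symmetric space $X=\bG(\R)/K_\infty$ has dimension $d=|\Phi^+|+r$.
We set
$$
	l_0=r-\rank K_\infty,
	\qquad
	q_0=(d-l_0)/2.
$$
Fix a prime $p$ and a compact open subgroup $K^p\subset\bG(\A_f^p)$,
and write $G=\bG(\Q_p)$.
Each compact open subgroup $K\subset G$ gives an arithmetic quotient
$$
	Y(K)=\bG(\Q)\backslash \big(X\times\bG(\A_f)\big)/K^pK.
$$
The completed cohomology and homology of this tower \cite{emerton,CE-survey} are
$$
	\tH^i=\varprojlim_s\varinjlim_K H^i(Y(K),\Z/p^s),
	\qquad
	\tH_i=\varprojlim_K H_i(Y(K),\Z_p).
$$
Compactly supported cohomology and Borel--Moore homology give groups
$\tH^i_c$ and $\tH_i^\BM$ in the same way.
The group $G$ acts on all four.
If $K$ is a uniform pro-$p$ group, then $\tH_i$ and $\tH_i^\BM$ are finitely
generated over $\Lambda=\Z_p[[K]]$.
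The \emph{codimension} of a module $N$ over a ring $R$ is the least $i$ with
$\Ext^i_R(N,R)\ne0$; it is infinite when $N=0$.

We shall study the following statement.
It is the conjecture of Calegari and Emerton (Conjecture 1.5 of \cite{CE-survey}),
in the form given by Hansen and Johansson (Conjecture 1.3 of \cite{HJ}),
with $p$ inverted.

\begin{conjecture}
	\label{CE}
	\begin{enumerate}
		\item
		For $i>q_0$, the spaces $\tH^i[1/p]$, $\tH^i_c[1/p]$, $\tH_i[1/p]$
		and $\tH_i^\BM[1/p]$ are zero.
		\item
		For $i<q_0$, the $\Lambda[1/p]$-modules $\tH_i[1/p]$ and $\tH_i^\BM[1/p]$
		have codimension at least $q_0+l_0-i$.
		\item
		For $i=q_0$, these two modules have codimension exactly $l_0$.
	\end{enumerate}
\end{conjecture}

Most of what is known concerns Shimura varieties.
Scholze \cite{scholze} proved the vanishing of $\tH_c^i$ for Shimura varieties of
Hodge type, and Hansen and Johansson \cite{HJ} proved the whole conjecture,
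integrally, for semi-simple groups of pre-abelian type.
The vanishing of $\tH^i$ for all Shimura varieties is due to
Rodr\'iguez Camargo \cite{camargo} with $p$ inverted, and to He \cite{he} integrally.
These proofs use $p$-adic geometry, and among our groups they apply only to $\Sp_{2r}$.

For the other groups, the theory of $L^2$-Betti numbers determines which of the
modules have codimension $0$ (see \cite{CE-bounds,BLLS}).
One also knows that $\tH_i$ is finitely generated over $\Z_p$ for $\SL_n$
when $n$ is large compared with $i$ \cite{CE-stability}.
The groups $\tH_i^\BM$ vanish for $i<r$ \cite{borel-serre}, so the first case of (2)
in Borel--Moore homology concerns $\tH_r^\BM$, the module of completed modular symbols.
Here the $L^2$-method gives codimension at least $1$, whereas the conjecture predicts
$$
	q_0+l_0-r=|\Phi^+|-q_0 .
$$
For $G_2$ we have $d=8$ and $q_0=4$.
The results just quoted show that $\tH^i[1/p]=0$ for $i\ge6$, and leave degree $5$ open.

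\subsection{Results and plan of the paper}

Our main result (Theorem \ref{main} in \S\ref{vanishingsec}) is that
\emph{Conjecture \ref{CE} is true for $G_2$, for every prime $p$ and every tame level.}

For the remaining types we prove in \S\ref{codimsec} (Theorem \ref{lowest})
the predicted bound in degree $r$:
\begin{equation}
	\label{bound}
	\codim \tH_r^\BM[1/p]\ \ge\ |\Phi^+|-q_0 .
\end{equation}
This holds at every prime for $\SL_n$, and at every prime $p\ge5$ in general.
The right hand side is the number of positive roots of $K_\infty$.
It is $\lfloor (n-1)^2/4\rfloor$ for $\SL_n$ and $56$ for $E_8$.
We do not control the $p$-power torsion in completed homology, nor do we prove the
strict inequalities which appear in the original formulation \cite{CE-survey}.

Both proofs start from a fact established in \S\ref{symbolsec}.
The module $\tH_r^\BM$ is generated by symbols attached to the maximal split tori of $\bG$,
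and each symbol is a torsion element over the Iwasawa algebra of many subgroups
of type $A_2$ or $B_2$.
For (\ref{bound}), we reduce modulo $p$ and fix a component of the characteristic variety.
If the torus is chosen well, then the root vectors of each such subgroup are algebraically
dependent on this component, relative to the Cartan subalgebra.
We are left with an extremal problem about sets of roots.
We solve it in \S\ref{countsec}, and the bound that comes out is $q_0$.

For $G_2$ there is only one subsystem of type $A_2$ that we can use,
and a different argument is needed.
In \S\ref{multsec} we study how the multiplicity of a module in codimension one
depends on the lattice in the Lie algebra used to define it.
For modular symbols this function of the lattice is $G$-invariant.
We show that it is also strictly contracted by an averaging operator,
so it must be zero (Theorem \ref{g2codim}).
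This use of averaging is modelled on the integral inequalities for functions on
spaces of lattices in \cite{EMM}.

\section{Relation to Modular Symbols}
\label{symbolsec}

\subsection{Some facts about Iwasawa algebras}

Let $\fg$ be the Lie algebra of $G$ and $\fg_0\subset\fg$ the Lie algebra of $\bG$ over $\Z_p$.
We write the adjoint action of $G$ as multiplication.
Call a lattice $L\subset p^2\fg_0$ \emph{small} if $[L,L]\subset p^2L$.
In this case $K_L=\exp L$ is a uniform subgroup of $G$.
We put $\Omega_L=\F_p[[K_L]]$ and write $\fm_L$ for its maximal ideal.
The same notation applies to $L\cap\fh$, where $\fh$ is a subalgebra of $\fg$.

The following facts are standard (see Chapters 7 and 9 of \cite{DDMS},
\cite{ardakov-brown} and \cite{venjakob}).
\begin{enumerate}
	\item[(a)]
	The ring $\Omega_L$ is a Noetherian domain with $\gr\Omega_L=\Sym(L/pL)$.
	The class of $\exp(x)-1$ in degree one is $x \bmod p$.
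	Thus the symbol of a non-zero element of $\Omega_{L\cap\fh}$ is a non-zero
	polynomial in the image of $L\cap\fh$.
	\item[(b)]
	For a finitely generated $\Omega_L$-module $N$, let $\Ch(N)$ be the support of $\gr N$.
	In a short exact sequence, the support for the middle term is the union of the other two.
	The codimension of $N$ is the codimension of $\Ch(N)$,
	and it does not change on restriction to a smaller $L$.
	\item[(c)]
	The rings $\Lambda$ and $\Lambda[1/p]$ are Auslander regular.
	In particular, every subquotient of $\Ext^i(N,\Lambda[1/p])$ has codimension
	at least $i$ when $N$ is finitely generated over $\Lambda[1/p]$.
\end{enumerate}

\subsection{The local system $\Lambda$}

Let $K\subset G$ be a uniform open subgroup, and put
$$
	\Gamma^p=\bG(\Q)\cap K^p,
	\qquad
	\Gamma=\Gamma^p\cap K.
$$
The group $\Gamma$ is torsion-free.
By strong approximation, $\Gamma^p$ is dense in $G$ and $Y(K)=\Gamma\backslash X$.

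Hill (\S2 of \cite{hill}) showed that $\tH^\bullet$ and $\tH^\bullet_c$ are the cohomology
groups of $Y(K)$ with coefficients in the continuous functions $K\to\Z_p$.
Dually, $\tH_\bullet$ and $\tH_\bullet^\BM$ are the homology groups of
$$
	\Lambda\otimes_{\Z[\Gamma]}C_\bullet(\bar X)
	\qquad\hbox{and}\qquad
	\Lambda\otimes_{\Z[\Gamma]}C_\bullet(\bar X,\partial\bar X),
$$
where $\bar X$ is the Borel--Serre bordification with a $\Gamma$-invariant triangulation.
These are finite complexes of finitely generated free $\Lambda$-modules.
By the duality of \cite{schneider-teitelbaum}, the space $\tH^i[1/p]$ is zero
if and only if $\tH_i[1/p]$ is zero, and similarly for $\tH_c^i$ and $\tH_i^\BM$.
Poincar\'e duality gives a spectral sequence (see \cite{CE-survey}):
\begin{equation}
	\label{duality}
	\Ext^i_\Lambda(\tH_j^\BM,\Lambda)\implies\tH_{d-i-j}.
\end{equation}

\begin{theorem}[\cite{BLLS,borel,gaboriau}]
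	\label{l2}
	The $\Lambda$-modules $\tH_i$ and $\tH_i^\BM$ have positive rank if
	$l_0=0$ and $i=q_0$, and are torsion modules otherwise.
\end{theorem}

Indeed, the rank of $\tH_i$ is the $i$-th $L^2$-Betti number of $\Gamma$ (\S2 of \cite{BLLS}).
These numbers are determined for cocompact lattices in \cite{borel},
and those of any two lattices in $\bG(\R)$ are proportional \cite{gaboriau}.
By (\ref{duality}), the modules $\tH_i^\BM$ and $\tH_{d-i}$ have the same rank.

\subsection{Apartments}

From now on, a \emph{torus} means a maximal $\Q$-split torus of $\bG$,
and Borel subgroups are defined over $\Q$.
Let $\bT$ be the standard torus and $x_\alpha$ the standard root homomorphisms.

The Steinberg module $\St$ is the reduced homology, in degree $r-1$,
of the Tits building of $\bG(\Q)$.
It is a submodule of the free abelian group on the Borel subgroups.
A torus $\bS$ has an apartment class $A_\bS\in\St$, which is the alternating sum
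of the Borel subgroups containing $\bS$.
It is well defined up to sign.

By the Solomon--Tits theorem \cite{solomon}, for any Borel subgroup $B$, the classes
$A_{B\cap C}$ with $C$ opposite to $B$ form a basis of $\St$.
The only Borel subgroup opposite to $B$ which occurs in $A_{B\cap C}$ is $C$.
Hence if $B$ is opposite to every Borel subgroup containing $\bS$, then
\begin{equation}
	\label{cone}
	A_\bS=\sum_{C\supset\bS}\pm A_{B\cap C}.
\end{equation}

The next lemma is well known for Levi subgroups (see \cite{reeder}).
We shall also need it for $\SL_3\subset G_2$.

\begin{lemma}
	\label{stmap}
	Let $\Psi\subset\Phi$ be a closed subsystem, and assume that the group $\bH$
	generated by its root subgroups is simply connected.
	Then there is an $\bH(\Q)$-linear map $\St_\bH\to\St$ which takes the
	standard apartment class $A'$ of $\bH$ to $A_\bT$.
\end{lemma}

\begin{proof}
Suppose first that $\Psi=\{\pm\alpha\}$, and write $\bH_\alpha\cong\SL_2$ for $\bH$.
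Let $B$ be a Borel subgroup containing $\bT$ and the image of $x_\alpha$.
The rule $h\infty\mapsto hBh^{-1}$ is an equivariant map from $\mathbb{P}^1(\Q)$
to the set of Borel subgroups, and it takes $[\infty]-[0]$ to $B-s_\alpha Bs_\alpha^{-1}$.
The alternating sum of these maps over all such $B$ takes $[\infty]-[0]$ to $A_\bT$.

In general, let $U\subset\bH(\Q)$ be generated by the positive root subgroups.
Then $\St_\bH$ is the free $\Z[U]$-module on $A'$,
so there is a $U$-linear map $\iota$ with $\iota(A')=A_\bT$.
Let $\alpha$ be a simple root of $\Psi$, and write $U=U'\,x_\alpha(\Q)$
with $U'$ normalized by $\bH_\alpha(\Q)$.
Apply the first case both in $\bH$ and in $\bG$.
It shows that $\Z[x_\alpha(\Q)]A'$ is a copy of $\St_{\bH_\alpha}$,
on which $\iota$ is $\bH_\alpha(\Q)$-linear.
The $U'$-translates of this copy span $\St_\bH$, so $\iota$ is $\bH_\alpha(\Q)$-linear.
Finally, the groups $\bH_\alpha(\Q)$ generate $\bH(\Q)$.
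\end{proof}

The identity $[\infty]-[0]=([\infty]-[1])+([1]-[0])$ now gives, for every root $\alpha$,
the usual three-term relation between modular symbols (compare \cite{ash-rudolph}):
\begin{equation}
	\label{threeterm}
	A_\bT=x_\alpha(1)A_\bT+x_{-\alpha}(1)A_\bT .
\end{equation}

\subsection{Modular symbols modulo $p$}

The pair $(\bar X,\partial\bar X)$ has homology $\St$ in degree $r$
and no other homology \cite{borel-serre}.
It follows that
\begin{equation}
	\label{bottom}
	\tH_i^\BM=0\hbox{ for }i<r,
	\qquad
	\tH_r^\BM=\Lambda\otimes_{\Z[\Gamma]}\St .
\end{equation}
The resulting map $\St\to\tH_r^\BM$ pushes a relative cycle forward to every level
of the tower.
It is therefore independent of $K$ and equivariant for $\Gamma^p$.

Let $M^\circ$ be the quotient of $\tH_r^\BM$ by its $p$-power torsion, and define
$$
	M=M^\circ/pM^\circ .
$$
We write $m_\bS\in M$ for the image of $A_\bS$.
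The group $G$ acts on $M$, and for each small $L$ the module $M$ is generated
over $\Omega_L$ by finitely many of the $m_\bS$.

\begin{lemma}
	\label{reduce}
	\begin{enumerate}
		\item
		$\codim\tH_r^\BM[1/p]\ge\codim M$.
		\item
		For $m\in M$, the codimension of $\Omega_Lm$ does not depend on $L$,
		and is unchanged when $m$ is replaced by $gm$ with $g\in G$.
	\end{enumerate}
\end{lemma}

\begin{proof}
Take $K=K_L$.
As $M^\circ$ has no $p$-torsion, we have
$\Ext^i_\Lambda(M^\circ,\Omega_L)=\Ext^i_{\Omega_L}(M,\Omega_L)$.
If this group is zero, then $p$ acts surjectively on $\Ext^i_\Lambda(M^\circ,\Lambda)$,
which is then zero by Nakayama's lemma.
This proves (1).

By (b), the codimension of $\Omega_Lm$ cannot decrease when $L$ shrinks.
It is the same for $L$ and $p^nL$, because $\Omega_Lm$ is a finite sum of
$K_L$-translates of $\Omega_{p^nL}m$.
It is therefore constant.
For the last claim, choose $L$ so that $gL$ is also small,
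and use $\Omega_{gL}\,gm=g\,\Omega_Lm$.
\end{proof}

If $\Phi\ne G_2$, then by a \emph{block} we mean an irreducible root system of rank two
which is the intersection of $\Phi$ with a plane.
If $\Phi=G_2$, then the only block is the set of long roots.
The root subgroups of a block generate a group isomorphic to $\SL_3$ or $\Sp_4$.

\begin{proposition}
	\label{torsion}
	Let $\bS$ be a torus, and let $\bH$ be the group generated by a block
	of roots of $\bS$, with $p$-adic Lie algebra $\fh$.
	For every small $L$, the element $m_\bS$ is annihilated by a non-zero
	element of $\Omega_{L\cap\fh}$.
\end{proposition}

\begin{proof}
Put $\Lambda_\bH=\Z_p[[K_{L\cap\fh}]]$ and $\Gamma_\bH=\Gamma^p\cap K_{L\cap\fh}$.
Since $\bS$ is $\bG(\Q)$-conjugate to $\bT$, Lemma \ref{stmap} gives a
$\Lambda_\bH$-linear map
$$
	\Lambda_\bH\otimes_{\Z[\Gamma_\bH]}\St_\bH\to M^\circ ,
$$
whose image contains the class of $A_\bS$.
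By (\ref{bottom}), the source is the module $\tH_2^\BM$ for the group $\bH$.
We have $l_0=1$ for $\SL_3$ and $q_0=3$ for $\Sp_4$,
so it is a torsion module by Theorem \ref{l2}.
Hence some non-zero $f\in\Lambda_\bH$ kills the class of $A_\bS$ in $M^\circ$.
As $M^\circ$ has no $p$-torsion, we may assume that $p$ does not divide $f$.
\end{proof}

\section{A Counting Argument for Root Systems}
\label{countsec}

We recall the values of $q_0$:
$$
\begin{array}{c|cccccccc}
	\Phi & A_{n-1} & B_n,\,C_n & D_n & E_6 & E_7 & E_8 & F_4 & G_2\\
	\hline
	q_0 & \lfloor n^2/4\rfloor & n(n+1)/2 & \lfloor n^2/2\rfloor & 20 & 35 & 64 & 14 & 4
\end{array}
$$

\begin{proposition}
	\label{count}
	Assume $\Phi\ne G_2$.
	If a subset $\Sigma\subset\Phi^+$ does not contain all the positive roots
	of any block, then $|\Sigma|\le q_0$.
\end{proposition}

\begin{proof}
We identify each root with the line which it spans.
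The hypothesis is then the same for $\Phi$ and for its dual,
so type $C_n$ follows from type $B_n$.

\emph{Type $A_{n-1}$.}
The set $\Sigma$ is a triangle-free graph on $n$ vertices.
By Mantel's theorem \cite{mantel}, it has at most $\lfloor n^2/4\rfloor$ edges.

\emph{Types $D$ and $E$.}
Normalize so that $(\alpha,\alpha)=2$.
Let $h=2|\Phi^+|/r$ be the Coxeter number, and put $s=|\Sigma|$.
Apart from $\alpha$ itself, there are $2h-4$ positive roots not orthogonal to $\alpha$.
They fall into $h-2$ pairs, one for each block containing $\alpha$.
If $\alpha\in\Sigma$, then $\Sigma$ contains at most one root from each pair, and so
$$
	\sum_{\beta\in\Sigma}(\alpha,\beta)^2\le 4+(h-2).
$$
The Gram matrix of $\Sigma$ has trace $2s$ and rank at most $r$.
Applying the Cauchy--Schwarz inequality to its eigenvalues, we find
$4s^2/r\le s(h+2)$, or equivalently $s\le d/2$.
This is the required bound except for $E_6$, where we must exclude $s=21$.

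If $s=21$, then the displayed inequality is an equality for all $\alpha\in\Sigma$,
so each block meets $\Sigma$ in $0$ or $2$ roots.
The function on $\Phi$ which is $-1$ on $\pm\Sigma$ and $1$ elsewhere
then extends to a character of the root lattice.
This gives an inner involution of $E_6$ whose $(-1)$-eigenspace has dimension $42$.
But the inner involutions of $E_6$ have centralizers of dimension $38$ or $46$,
so this eigenspace has dimension $40$ or $32$.

\emph{Type $B_n$.}
The roots are $e_i$ and $e_i\pm e_j$.
We use induction on $n\ge0$.
If $\Sigma$ never contains both $e_i+e_j$ and $e_i-e_j$,
then $|\Sigma|\le\binom n2+n$ as required.
Suppose it contains both.
Then it contains at most one of $e_i$ and $e_j$.
For $k\ne i,j$, it cannot contain both a root $e_i\pm e_k$ and a root $e_j\pm e_k$,
since these form a block with one of $e_i\pm e_j$.
Hence at most $2+1+2(n-2)$ elements of $\Sigma$ involve $i$ or $j$.
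By induction,
$$
	|\Sigma|\le (2n-1)+\tfrac12(n-2)(n-1)=\tfrac12n(n+1).
$$

\emph{Type $F_4$.}
Suppose $\Sigma$ omits $x$ of the $12$ long and $y$ of the $12$ short positive roots.
The long roots form a system $D_4$, so $x\ge 12-8=4$.
The short positive roots fall into three sets of four,
each of which forms a system $B_4$ with the long roots.
The blocks of these subsystems are blocks of $F_4$,
so $\Sigma$ omits at least $16-10=6$ roots from each $B_4$.
Hence $x=4$ implies $y\ge6$.
By duality, $y\ge4$, and $y=4$ implies $x\ge 6$.
In all cases $x+y\ge10$, so $|\Sigma|\le14$.
\end{proof}

\section{The Codimension in the Lowest Degree}
\label{codimsec}

\begin{theorem}
	\label{lowest}
	Assume that $\bG=\SL_n$, or that $p\ge5$ and $\Phi\ne G_2$.
	Then for every tame level,
	$$
		\codim\tH_r^\BM[1/p]\ge|\Phi^+|-q_0 .
	$$
\end{theorem}

\begin{proof}
Let $c=\codim M$.
By Lemma \ref{reduce} it is enough to bound $c$, and we may assume $M\ne0$.
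We work with $L=p^2\fg_0$ and $\Omega=\Omega_L$,
and identify $L/pL$ with $\bar\fg=\fg_0/p\fg_0$.
For a subspace $\fh\subset\fg$, we write $\bar\fh$ for the image of
$\fh\cap\fg_0$ in $\bar\fg$.
The argument has four steps.

\subsection{A function on subspaces}

Call a torus \emph{integral} if it is conjugate to $\bT$ under $\bG(\Z_{(p)})$.
Since $\Gamma^p$ is dense in $G$, every torus is $\Gamma^p$-conjugate to an integral one.
By (b) and Lemma \ref{reduce}(2), there is therefore an integral torus $\bS$
such that $\Omega m_\bS$ has codimension $c$.
Choose a prime $\fP\in\Ch(\Omega m_\bS)$ of height $c$,
and let $F$ be the fraction field of $\Sym(\bar\fg)/\fP$.

For a subspace $W\subset\bar\fg$, let $\F_p(W)$ be the subfield of $F$
generated by the image of $W$, and define
$$
	\delta(W)=\dim W-\trdeg\F_p(W).
$$
This is a non-negative increasing function of $W$, and $\delta(\bar\fg)=c$.
The transcendence degree of $\F_p(W+W')$ over $\F_p(W)$ is at most
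that of $\F_p(W')$ over $\F_p(W\cap W')$.
Hence
\begin{equation}
	\label{super}
	\delta(W+W')+\delta(W\cap W')\ge\delta(W)+\delta(W').
\end{equation}

\subsection{Choice of a torus}

Among the integral tori $\bS$ with $\fP\in\Ch(\Omega m_\bS)$,
choose one whose reduced Lie algebra has the least value of $\delta$.
After conjugating $\bT$ and the $x_\alpha$ by an element of $\bG(\Z_{(p)})$,
we may assume that it is $\bT$.
Write
$$
	\bar\fg=\bar\ft\oplus\bigoplus_{\alpha\in\Phi}\F_pE_\alpha .
$$
Choose $\Theta\subset\Phi$ so that the $E_\alpha$ with $\alpha\in\Theta$
form a transcendence basis of $F$ over $\F_p(\bar\ft)$.
Adding any of these vectors to $\bar\ft$ leaves $\delta$ unchanged.
Let
$$
	\Sigma=\{\alpha\in\Phi^+:\alpha\in\Theta\hbox{ and }-\alpha\in\Theta\}.
$$
We have $|\Theta|\le|\Phi^+|+|\Sigma|$ and
$r+2|\Phi^+|-c=\trdeg F=r-\delta(\bar\ft)+|\Theta|$.
Therefore
\begin{equation}
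	\label{ccount}
	c\ge|\Phi^+|-|\Sigma|+\delta(\bar\ft).
\end{equation}

\subsection{The common kernel of $\Sigma$}

We regard roots as linear forms on $\bar\ft$, and put
$\fz=\bigcap_{\alpha\in\Sigma}\ker\alpha\subset\bar\ft$.
We claim that
\begin{equation}
	\label{kernel}
	\delta(\fz)=\delta(\bar\ft).
\end{equation}
By (\ref{super}), the subspaces of $\bar\ft$ on which $\delta$ takes the value
$\delta(\bar\ft)$ are closed under intersection.
So we need only treat $\ker\alpha$, where $\alpha\in\Sigma$ is non-zero on $\bar\ft$.

By (\ref{threeterm}) and (b), there is an element $u\in\{x_\alpha(1),x_{-\alpha}(1)\}$
such that $\fP\in\Ch(\Omega m_{u\bT u^{-1}})$.
Our choice of $\bT$ gives $\delta(u\bar\ft)\ge\delta(\bar\ft)$.
For $H\in\bar\ft$ we have $uH=H\mp\alpha(H)E_{\pm\alpha}$, and so
$$
	\bar\ft+u\bar\ft=\bar\ft\oplus\F_pE_{\pm\alpha},
	\qquad
	\bar\ft\cap u\bar\ft=\ker\alpha .
$$
Both $\alpha$ and $-\alpha$ lie in $\Theta$,
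so $\delta(\bar\ft+u\bar\ft)=\delta(\bar\ft)$.
Now (\ref{super}) gives $\delta(\ker\alpha)\ge\delta(u\bar\ft)\ge\delta(\bar\ft)$.
This proves (\ref{kernel}).

\subsection{Blocks contained in $\Sigma$}

Suppose that $\Sigma$ contains all the positive roots of a block $\Psi$,
and let $\fh$ be the corresponding Lie algebra.
As $\Psi$ is the root system of a Levi subgroup, its coroots span a direct summand
of the coroot lattice.
Thus $\bar\fh$ is spanned by the two simple coroots of $\Psi$ and the $E_\alpha$
with $\alpha\in\Psi$.

By Proposition \ref{torsion}, the module $\Omega m_\bT$ is a quotient of
$\Omega/\Omega f$ for some non-zero $f\in\Omega_{L\cap\fh}$.
The symbol of $f$ lies in $\fP$, so $\delta(\bar\fh)\ge1$.
On the other hand $\Psi\subset\Theta$, so by (\ref{kernel}),
$$
	\delta(\fz+\bar\fh)\le\delta(\bar\ft+\bar\fh)=\delta(\bar\ft)=\delta(\fz).
$$
From (\ref{super}) we obtain
\begin{equation}
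	\label{centre}
	\delta(\fz\cap\bar\fh)\ge1 .
\end{equation}
In particular, a non-zero combination of the simple coroots of $\Psi$ is killed
by the roots of $\Psi$.
So $p$ divides the determinant of the Cartan matrix of $\Psi$,
which is $3$ for $A_2$ and $2$ for $B_2$.

If $p\ge5$, or if $\bG=\SL_n$ and $p=2$, then this is impossible.
Proposition \ref{count} gives $|\Sigma|\le q_0$,
and the theorem follows from (\ref{ccount}).

Finally let $\bG=\SL_n$ and $p=3$, and regard $\Sigma$ as a graph on $\{1,\dots,n\}$.
For a triangle $I$ of this graph, let $z_I$ be the diagonal matrix with entries
$1$ on $I$ and $0$ elsewhere.
It spans the centre of $\bar\fh$, so (\ref{centre}) says that $z_I\in\fz$
and $\delta(\F_3z_I)=1$.
The first statement means that no edge of $\Sigma$ leaves $I$.
The triangles are therefore disjoint, and the $z_I$ are linearly independent.
By (\ref{super}), there are at most $\delta(\bar\ft)$ of them.
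Removing one edge from each and applying Proposition \ref{count},
we get $|\Sigma|\le q_0+\delta(\bar\ft)$.
The theorem again follows from (\ref{ccount}).
\end{proof}

\section{Multiplicities in Codimension One}
\label{multsec}

\subsection{Changing the lattice}

Let $L$ be a small lattice, of rank $D$, and let $N$ be a finitely generated
torsion $\Omega_L$-module.
Its multiplicity in codimension one is
$$
	e_L(N)=\lim_{s\to\infty}\frac{(D-1)!}{s^{D-1}}\dim_{\F_p}N/\fm_L^sN .
$$
This is a non-negative integer, which is additive in short exact sequences
and vanishes exactly when $\codim N\ge2$.
We fix a Haar measure on $\fg$ and define
$$
	\nu_N(L)=\vol(L)\,e_L(N).
$$

\begin{lemma}
	\label{monotone}
	Let $L'$ be a small lattice with $L'\subset p^aL$, where $a\ge0$.
	Then $\nu_N(L')\le p^{-a}\nu_N(L)$, with equality if $L'=p^aL$.
\end{lemma}

\begin{proof}
Choose a basis $y_1,\dots,y_D$ of $L$ and integers $a_i\ge a$
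such that the $p^{a_i}y_i$ form a basis of $L'$.
Let $R=\gr\Omega_L=\F_p[Y_1,\dots,Y_D]$.
Let $R'$ be the subring generated by the $Y_i^{p^{a_i}}$,
and $J$ the ideal of $R'$ which they generate.
The element
$$
	\exp(p^{a_i}y_i)-1=(\exp(y_i)-1)^{p^{a_i}}\in\fm_{L'}
$$
has symbol $Y_i^{p^{a_i}}$.
Hence for the filtration induced from $N$, the open subspace $\fm_{L'}^sN$
satisfies $\gr(\fm_{L'}^sN)\supset J^s\gr N$.
It follows that $e_{L'}(N)$ is at most the multiplicity in codimension one
of the $R'$-module $\gr N$ at $J$.

We claim that this multiplicity is at most $p^{-a}[L:L']\,e_L(N)$.
By additivity we may replace $\gr N$ by $R/PR$, where $P$ is a non-zero homogeneous
polynomial, and $e_L(N)$ by $\deg P$.
The ring $R$ is free of rank $[L:L']$ over $R'$, and the multiplicity of $R/PR$
is the $J$-adic order of the norm of $P$.
This norm is homogeneous of degree $[L:L']\deg P$ in the $Y_i$,
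and each generator of $J$ has degree at least $p^a$.
This proves the claim, and with it the inequality.

If $L'=p^aL$, then $\fm_{L'}\subset\fm_L^{p^a}$.
This gives $e_{L'}(N)\ge p^{a(D-1)}e_L(N)$, which is the reverse inequality.
\end{proof}

\subsection{Induction}

Fix an integer $n\ge4$, and put $L_1=p^{n+2}\fg_0$.
For $m\le n$, let $\cL(m)$ be the set of lattices between $p^mL_1$ and $L_1$.
Every $L\in\cL(n)$ satisfies $[L_1,L_1]\subset p^2L$.
Hence $L$ is small and $K_L$ is normal in $K_{L_1}$.

\begin{lemma}
	\label{induced}
	Let $\fh\ne0$ be a subalgebra of $\fg$ and let $f\in\Omega_{L_1\cap\fh}$ be non-zero.
	If $N$ is a subquotient of $\Omega_{L_1}/\Omega_{L_1}f$,
	then for $L\in\cL(n)$ the number $\nu_N(L)$ depends only on $L\cap\fh$.
\end{lemma}

\begin{proof}
The module $I=\Omega_{L_1}/\Omega_{L_1}f$ is induced from
$I_0=\Omega_{L_1\cap\fh}/\Omega_{L_1\cap\fh}f$.
Since $K_L$ is normal in $K_{L_1}$, the restriction of $I$ to $K_L$ is a direct sum of
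$[L_1:L]/[L_1\cap\fh:L\cap\fh]$ conjugates of $\Omega_L\otimes_{\Omega_{L\cap\fh}}I_0$.
As $\gr\Omega_L$ is a polynomial ring over $\gr\Omega_{L\cap\fh}$,
each summand has multiplicity $e_{L\cap\fh}(I_0)$.
Therefore
$$
	\nu_I(L)=\vol(L_1)\,\frac{e_{L\cap\fh}(I_0)}{[L_1\cap\fh:L\cap\fh]},
$$
which depends only on $L\cap\fh$.

Now let $L^\flat=(L\cap\fh)+p^nL_1$.
This lattice is contained in $L$ and has the same intersection with $\fh$.
The function $N\mapsto\nu_N(L)-\nu_N(L^\flat)$ is additive,
is non-negative by Lemma \ref{monotone}, and vanishes on $I$.
It therefore vanishes on every subquotient of $I$.
\end{proof}

Let $\fh_1,\dots,\fh_4$ be subspaces of $\fg$ with intersection $\fw$.
The map $\fg/\fw\to\bigoplus\fg/\fh_i$ is injective, so for all sufficiently
large $n$ we have
\begin{equation}
	\label{deep}
	\bigcap_i(\fh_i+p^n\fg_0)\subset\fw+p^4\fg_0 .
\end{equation}

\begin{lemma}
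	\label{intersect}
	Assume (\ref{deep}).
	Let $\nu$ be an increasing function on $\cL(n)$ which, for each $i$,
	depends only on $L\cap\fh_i$.
	Then for $L,L'\in\cL(4)$,
	\begin{equation}
		\label{control}
		L\cap\fw\subset L'\implies\nu(L)\le\nu(L').
	\end{equation}
\end{lemma}

\begin{proof}
Apply the four operations $L\mapsto(L\cap\fh_i)+p^nL_1$ one after another,
and call the result $L^*$.
Each operation shrinks the lattice and preserves $\nu$.
Using (\ref{deep}), rescaled from $\fg_0$ to $L_1$, we have
$$
	L^*\subset L\cap\bigcap_i(\fh_i+p^nL_1)
	\subset L\cap(\fw+p^4L_1)
	=(L\cap\fw)+p^4L_1\subset L' .
$$
Hence $\nu(L)=\nu(L^*)\le\nu(L')$.
\end{proof}

\subsection{The group $G_2$}

For the rest of the paper $\bG=G_2$.
Let $\alpha$ and $\beta$ be the short and the long simple root,
and $\theta=3\alpha+2\beta$ the highest root.
For a torus $\bS$, let $\fh(\bS)\cong\mathfrak{sl}_3$ be the subalgebra
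generated by its long root spaces.
For a Borel subgroup $C$, let $\fw(C)$ be the sum of its two highest root spaces.
This is a $\bG(\Z_p)$-conjugate of
$$
	\fw_0=\fg_{3\alpha+\beta}\oplus\fg_{3\alpha+2\beta}.
$$

\begin{lemma}
	\label{generic}
	Let $\bS$ be a torus.
	There are Borel subgroups $B_1,\dots,B_{37}$ with the following property.
	For each of the twelve Borel subgroups $C\supset\bS$,
	all the $B_j$ are opposite to $C$,
	and any four of the algebras $\fh(B_j\cap C)$ have intersection $\fw(C)$.
\end{lemma}

\begin{proof}
Let $V$ be the seven-dimensional representation of $\bG$.
For any torus $\bS'$, the algebra $\fh(\bS')$ is the annihilator of the
zero weight line $V^{\bS'}$.
Let $V_C$ be the sum of $V^\bS$ and the three weight lines which are positive for $C$.
As $B$ runs over the Borel subgroups opposite to $C$, the lines $V^{B\cap C}$
run over the $C$-orbit of $V^\bS$.
This orbit spans $V_C$.

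Choose the $B_j$ one at a time, so that for each $C$ the group $B_j$ is opposite to $C$
and $V^{B_j\cap C}$ is not in the span of three or fewer of the earlier lines.
These are finitely many non-empty open conditions on the flag variety,
whose rational points are Zariski dense.
Any four of the lines then span $V_C$.

It remains to find the annihilator of $V_C$.
Under $\fh(\bS)$ we have $V=V^\bS\oplus E\oplus E^*$,
where $E$ is a three-dimensional representation containing the highest weight line $\ell$.
In these terms $V_C=V^\bS\oplus\ell\oplus\ell^\perp$.
Its annihilator consists of the endomorphisms of $E$ which kill $\ell$
and have image in $\ell$.
This is $\fw(C)$.
\end{proof}

Let $t=\theta^\vee(p)\in G$.
The cocharacter $\theta^\vee$ has weight $y$ on the root $x\alpha+y\beta$,
so its weights on $\fg$ lie between $-2$ and $2$.
We write $dk$ for the Haar probability measure on $\bG(\Z_p)$.

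\begin{lemma}
	\label{contract}
	There is a locally constant function $j:\bG(\Z_p)\to\{1,-1,-2\}$ such that
	$t\fg_0\cap k\fw_0\subset p^{j(k)}\fg_0$ for all $k$, and
	$$
		\eta:=\int p^{-j(k)}\,dk<1 .
	$$
\end{lemma}

\begin{proof}
Define the \emph{height} of a non-zero vector in $\bar\fg$ to be the largest weight of
$\theta^\vee$ in which it has a non-zero component.
Let $j(k)$ be the least height of a non-zero vector in $k\bar\fw_0$.
Suppose $Z\in\fg_0\cap k\fw_0$ is primitive and $p^iZ\in t\fg_0$.
Then $Z$ has a unit coordinate in some weight $y\ge j(k)$, and so $i\ge y\ge j(k)$.
This proves the inclusion.

The height is invariant under the negative Borel subgroup $B^-(\F_p)$.
The plane $\bar\fw_0$ is stable under the standard parabolic subgroup $Q$
whose Levi factor has roots $\pm\beta$.
Hence $j$ is constant on each of the six $B^-(\F_p)$-orbits in $\bG(\F_p)/Q(\F_p)$.
The Bruhat decomposition gives the following table:
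$$
\begin{array}{c|c|c|c}
	w & \hbox{roots of }w\fw_0 & j & \hbox{size of orbit}\\
	\hline
	1 & 3\alpha+\beta,\ 3\alpha+2\beta & 1 & p^5\\
	s_\alpha & \beta,\ 3\alpha+2\beta & 1 & p^4\\
	s_\beta s_\alpha & -\beta,\ 3\alpha+\beta & -1 & p^3\\
	s_\alpha s_\beta s_\alpha & -3\alpha-\beta,\ \beta & -1 & p^2\\
	(s_\beta s_\alpha)^2 & -3\alpha-2\beta,\ -\beta & -2 & p\\
	s_\alpha(s_\beta s_\alpha)^2 & -3\alpha-2\beta,\ -3\alpha-\beta & -2 & 1
\end{array}
$$
Thus
$$
	\eta=\frac{2p^4+3p^3+p^2}{p^5+p^4+p^3+p^2+p+1}.
$$
The denominator exceeds the numerator by $(p+1)\big(p^3(p-2)+1\big)$,
which is positive for every prime $p$.
\end{proof}

\begin{theorem}
	\label{g2codim}
	For $\bG=G_2$, every prime $p$ and every tame level,
	$$
		\codim\tH_2^\BM[1/p]\ge2 .
	$$
\end{theorem}

\begin{proof}
By Proposition \ref{torsion}, the module $M$ is a torsion module.
By Lemma \ref{reduce}, it is enough to show that $\nu_M$ vanishes on some small lattice.

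Choose a finite set of tori whose symbols generate $M$ over $\Omega_{p^2\fg_0}$.
For each of these tori, choose Borel subgroups $B_j$ as in Lemma \ref{generic}.
Next choose $n\ge 4$ so large that (\ref{deep}) holds for each of the finitely many
quadruples of algebras occurring in that lemma.
This fixes $L_1$, and we put $\Omega=\Omega_{L_1}$.

We work in the category of finitely generated torsion $\Omega$-modules,
modulo those of codimension at least $2$.
Its objects have finite length, since $e_{L_1}$ is additive and takes positive integer
values on non-zero objects.
For $L\in\cL(n)$, the function $N\mapsto\nu_N(L)$ is additive on this category.

Let $\bS$ be one of the chosen tori and $N$ a composition factor of $\Omega m_\bS$.
By (\ref{cone}), for each $j$ we have
$$
	\Omega m_\bS\subset\sum_{C\supset\bS}\Omega m_{B_j\cap C}.
$$
So for each $j$ there is a $C$ such that $N$ is a composition factor of
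$\Omega m_{B_j\cap C}$.
Since $37>3\cdot12$, some $C$ occurs for four values of $j$.
For each of these four, Proposition \ref{torsion} and Lemma \ref{induced} show that
$\nu_N(L)$ depends only on $L\cap\fh(B_j\cap C)$.
By Lemmas \ref{monotone} and \ref{intersect},
the function $\nu_N$ satisfies (\ref{control}) with $\fw=\fw(C)$.

The module $M$ is a finite sum of translates $k\,\Omega m_\bS$,
with $\bS$ in our chosen set and $k\in\bG(\Z_p)$.
Such an element $k$ normalizes $K_{L_1}$, and $\nu_{kN}(kL)=\nu_N(L)$.
Hence for \emph{every} composition factor $N$ of $M$,
the function $\nu_N$ satisfies (\ref{control}) with $\fw=k_N\fw_0$
for some $k_N\in\bG(\Z_p)$.

Put $L_0=p^2L_1$.
For $k\in\bG(\Z_p)$, the lattices $k_Nk^{-1}tL_0$ and $p^{j(k)}L_0$ lie in $\cL(4)$.
By Lemma \ref{contract},
$$
	k_Nk^{-1}tL_0\cap k_N\fw_0\subset p^{j(k)}L_0 .
$$
Using (\ref{control}) and the case of equality in Lemma \ref{monotone}, we obtain
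$$
	\nu_N(k_Nk^{-1}tL_0)\le\nu_N(p^{j(k)}L_0)=p^{-j(k)}\nu_N(L_0).
$$
We integrate over $k$, and then sum over the composition factors of $M$.
This gives
$$
	\int\nu_M(ktL_0)\,dk\le\eta\,\nu_M(L_0).
$$

On the other hand, the whole group $G$ acts on $M$.
The element $g=kt$ intertwines the actions of $K_{L_0}$ and $K_{gL_0}$ on $M$,
and it preserves volumes in $\fg$.
Hence $\nu_M(ktL_0)=\nu_M(L_0)$ for all $k$.
Since $\eta<1$, we conclude that $\nu_M(L_0)=0$.
\end{proof}

\section{The Vanishing Theorem}
\label{vanishingsec}

To compare cohomology with compactly supported cohomology,
we use the following consequence of Hill's analysis of the Borel--Serre boundary.

\begin{theorem}[\S5 of \cite{hill}]
	\label{boundary}
	Suppose that the derived group of every proper Levi subgroup of $\bG$
	has a symmetric space of dimension at most $b$.
	Then the map $\tH^i_c\to\tH^i$ is an isomorphism for $i\ge b+2$.
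\end{theorem}

For $G_2$ we may take $b=2$.

\begin{theorem}
	\label{main}
	Conjecture \ref{CE} holds for $\bG=G_2$, for every prime $p$ and every tame level.
	That is:
	\begin{enumerate}
		\item
		$\tH^i[1/p]=\tH^i_c[1/p]=\tH_i[1/p]=\tH_i^\BM[1/p]=0$ for $i>4$;
		\item
		$\tH_i[1/p]$ and $\tH_i^\BM[1/p]$ have codimension at least $4-i$ for $i<4$;
		\item
		$\tH_4[1/p]$ and $\tH_4^\BM[1/p]$ have codimension $0$.
	\end{enumerate}
\end{theorem}

\begin{proof}
We invert $p$ throughout.
Part (3) is contained in Theorem \ref{l2}.

The modules $\tH_0^\BM$ and $\tH_1^\BM$ are zero by (\ref{bottom}).
The module $\tH_2^\BM$ has codimension at least $2$ by Theorem \ref{g2codim},
and $\tH_3^\BM$ has codimension at least $1$ by Theorem \ref{l2}.
This is (2) for Borel--Moore homology.

It follows that the terms of (\ref{duality}) with $i+j<4$ are zero.
Since $d=8$, we get $\tH_i=0$, and hence $\tH^i=0$, for $i>4$.
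By Theorem \ref{boundary} we also have $\tH_c^i=0$, and hence $\tH_i^\BM=0$, for $i>4$.
This proves (1).

Finally we use (\ref{duality}) once more.
It gives a finite filtration of $\tH_i$ whose graded pieces are subquotients of the modules
$\Ext^{8-i-j}(\tH_j^\BM,\Lambda[1/p])$.
By (1), only $j\le4$ contributes.
By (c), each piece has codimension at least $4-i$.
This completes the proof of (2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{ardakov-brown}
K.~Ardakov and K.~A.~Brown,
\emph{Ring-theoretic properties of Iwasawa algebras: a survey},
Doc. Math., Extra Volume Coates (2006), 7--33.

\bibitem{ash-rudolph}
A.~Ash and L.~Rudolph,
\emph{The modular symbol and continued fractions in higher dimensions},
Invent. Math. \textbf{55} (1979), 241--250.

\bibitem{BLLS}
N.~Bergeron, P.~Linnell, W.~L\"uck and R.~Sauer,
\emph{On the growth of Betti numbers in $p$-adic analytic towers},
Groups Geom. Dyn. \textbf{8} (2014), 311--329.

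\bibitem{borel}
A.~Borel,
\emph{The $L^2$-cohomology of negatively curved Riemannian symmetric spaces},
Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{10} (1985), 95--105.

\bibitem{borel-serre}
A.~Borel and J.-P.~Serre,
\emph{Corners and arithmetic groups},
Comment. Math. Helv. \textbf{48} (1973), 436--491.

\bibitem{CE-bounds}
F.~Calegari and M.~Emerton,
\emph{Bounds for multiplicities of unitary representations of cohomological type
in spaces of cusp forms},
Ann. of Math. \textbf{170} (2009), 1437--1446.

\bibitem{CE-survey}
F.~Calegari and M.~Emerton,
\emph{Completed cohomology---a survey},
in: Non-abelian fundamental groups and Iwasawa theory,
London Math. Soc. Lecture Note Ser. 393 (2012), 239--257.

\bibitem{CE-stability}
F.~Calegari and M.~Emerton,
\emph{Homological stability for completed homology},
Math. Ann. \textbf{364} (2016), 1025--1041.

\bibitem{DDMS}
J.~D.~Dixon, M.~P.~F.~du Sautoy, A.~Mann and D.~Segal,
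\emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem{emerton}
M.~Emerton,
\emph{On the interpolation of systems of eigenvalues attached to automorphic
Hecke eigenforms},
Invent. Math. \textbf{164} (2006), 1--84.

\bibitem{EMM}
A.~Eskin, G.~Margulis and S.~Mozes,
\emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture},
Ann. of Math. \textbf{147} (1998), 93--141.

\bibitem{gaboriau}
D.~Gaboriau,
\emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{95} (2002), 93--150.

\bibitem{HJ}
D.~Hansen and C.~Johansson,
\emph{Perfectoid Shimura varieties and the Calegari--Emerton conjectures},
J. London Math. Soc. \textbf{108} (2023); arXiv:2011.03951.

\bibitem{he}
T.~He,
\emph{Perfectoidness via Sen theory and applications to Shimura varieties},
J. Amer. Math. Soc., doi:10.1090/jams/1060; arXiv:2407.14488.

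\bibitem{hill}
R.~Hill,
\emph{On Emerton's $p$-adic Banach spaces},
Int. Math. Res. Not. (2010).
Section numbers refer to the arXiv version of August 2007.

\bibitem{mantel}
W.~Mantel,
\emph{Problem 28}, Wiskundige Opgaven \textbf{10} (1907), 60--61.

\bibitem{reeder}
M.~Reeder,
\emph{The Steinberg module and the cohomology of arithmetic groups},
J. Algebra \textbf{141} (1991), 287--315.

\bibitem{camargo}
J.~E.~Rodr\'iguez Camargo,
\emph{Locally analytic completed cohomology}, arXiv:2209.01057.

\bibitem{schneider-teitelbaum}
P.~Schneider and J.~Teitelbaum,
\emph{Banach space representations and Iwasawa theory},
Israel J. Math. \textbf{127} (2002), 359--380.

\bibitem{scholze}
P.~Scholze,
\emph{On torsion in the cohomology of locally symmetric varieties},
Ann. of Math. \textbf{182} (2015), 945--1066.

\bibitem{solomon}
L.~Solomon,
\emph{The Steinberg character of a finite group with $BN$-pair},
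in: Theory of finite groups, Benjamin, 1969, 213--221.
For infinite fields see also \S8 of \cite{borel-serre}.

\bibitem{venjakob}
O.~Venjakob,
\emph{On the structure theory of the Iwasawa algebra of a $p$-adic Lie group},
J. Eur. Math. Soc. \textbf{4} (2002), 271--311.

\end{thebibliography}

\end{document}
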